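\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{importedtheorem}[theorem]{Imported theorem}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\PPSZ}{\textnormal{\textsc{PPSZ}}}
\newcommand{\Forced}{\mathrm{Forced}}
\newcommand{\KL}{\mathrm{KL}_2}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cnew}{c_{\mathrm{new}}}

\begin{document}

\title{Beyond $\pi^2/6$: The Savings of PPSZ For $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One run of the PPSZ algorithm of Paturi, Pudl\'ak, Saks, and Zane solves a satisfiable $k$-CNF formula on $n$ variables with probability at least $2^{-n+(\pi^2/6-o(1))n/k}$. Later refinements have changed only terms of lower order in $k$. In the other direction, the savings of the algorithm were known to be at most $2/k$ when its inference rule is weak, but only $O(\log k/k)$ when it may use resolution of large width. We ask whether any of these three bounds is the truth.

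Our analysis delays, in the reversed order of the variables, those variables that would almost certainly be guessed anyway. A counting argument on the first three levels of the clause trees shows that this improves on the classical estimate for every formula. Our hard instances come from low-density parity-check codes and from graph formulas with asymmetric constraints.

We prove that none of the three bounds is tight. For all large $k$, the unmodified algorithm has savings at least $(\pi^2/6+10^{-8})/k$ on every satisfiable formula. The same constant improves the coding lemma for isolated solutions and the depth-three lower bound for codes. With resolution of any width $o(n)$, the savings are at most $3/(k-2)$, so their order is exactly $1/k$. At any fixed implication strength they are at most $1.99/k$ for large $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A uniformly random assignment satisfies a satisfiable formula on $n$ variables with probability at least $2^{-n}$. An algorithm that succeeds with probability $2^{-n+sn}$ is said to have \emph{savings} $s$. For $k$-CNF formulas, whose clauses have at most $k$ literals, Paturi, Pudl\'ak, and Zane~\cite{PPZ} obtained savings $1/k$ in polynomial time. Their proof also bounds the number of isolated solutions of a formula, and hence gives lower bounds for depth-three circuits. In 1998, Paturi, Pudl\'ak, Saks, and Zane~\cite{PPSZ} raised the constant from $1$ to $\pi^2/6$, both for the algorithm and for the number of sufficiently isolated solutions.

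Their algorithm visits the variables in a uniformly random order. In the version $\PPSZ_w$ with \emph{implication strength} $w$, a variable is \emph{forced} if at most $w$ clauses of the residual formula imply its value. Otherwise it is \emph{guessed} with a fair coin. In \emph{strong} PPSZ with width $w$, a variable is forced if resolution of width $w$ derives its value from the residual formula. For either rule, let $\Forced(\alpha)$ count the forced variables along the run that agrees with a satisfying assignment $\alpha$. Averaging over the order gives
\begin{equation}\label{eq:success}
 \Prb[\text{the output is }\alpha]=\E\bigl[2^{-n+\Forced(\alpha)}\bigr].
\end{equation}

The classical analysis applies Jensen's inequality to~\eqref{eq:success}. Scheder~\cite{Scheder} showed that the resulting bound can be improved for every $k\ge3$, and Jiang and Cai~\cite{JC} sharpened his estimate for $k=3$. Hansen, Kaplan, Zamir, and Zwick~\cite{HKZZ} had obtained improvements by biasing the guesses. As Scheder points out, both general methods add only $o(1/k)$ to the savings and leave the constant $\pi^2/6$ in place. For depth-three circuits with bottom fan-in $k$, Gurumukhani et al.~\cite{GKPRST} describe improving the constant of~\cite{PPSZ} as a central challenge.

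Hard instances limit what any analysis can achieve. Pudl\'ak, Scheder, and Talebanfard~\cite{PST} showed that $\PPSZ_w$ has savings at most $2/k$. For strong PPSZ with large width they obtained only $O(\log k/k)$. This left open whether resolution in subexponential time can raise the savings by an unbounded factor.

This paper asks how the savings of the unmodified algorithm behave as $k$ grows. Is the leading constant $\pi^2/6$, is it $2$, and does it remain bounded when the inference rule is strengthened?

\subsection{Our results}

A satisfying assignment is \emph{$h$-isolated} if no other satisfying assignment lies within Hamming distance $h$ of it. A unique satisfying assignment is $h$-isolated for every $h$. Put
\[
 \cnew=\frac{\pi^2}{6}+10^{-8}.
\]

\begin{theorem}[Unique-$k$-SAT and isolated solutions]\label{thm:main}
There are absolute constants $h$ and $k_0$ with the following property. Let $k\ge k_0$, $n\ge2k$, and $w\ge k^h$. For every $k$-CNF formula $F$ on $n$ variables and every $h$-isolated satisfying assignment $\alpha$,
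\[
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-n+\cnew n/k}.
\]
\end{theorem}

The constant carries over to arbitrary satisfiable formulas without loss.

\begin{theorem}[General $k$-SAT]\label{thm:general}
Let $k\ge k_0$, $n\ge4k$, and $w\ge k^h$. For every satisfiable $k$-CNF formula $F$ on $n$ variables,
\[
 \Prb[\PPSZ_w(F)\text{ succeeds}]\ge2^{-n+\cnew n/k}.
\]
\end{theorem}

\begin{corollary}[Coding lemma and depth-three circuits]\label{cor:coding}
Let $k\ge k_0$ and $n\ge2k$. A $k$-CNF formula on $n$ variables has at most $2^{n-\cnew n/k}$ satisfying assignments that are $h$-isolated. Every disjunction of $k$-CNF formulas that decides membership in a binary BCH code of length $n$ and designed distance $2h+1$ consists of at least $2^{\cnew n/k-O(\log n)}$ formulas.
\end{corollary}

An implication from $w$ clauses involves at most $kw$ variables, so Theorems~\ref{thm:main} and~\ref{thm:general} also hold for strong PPSZ with width at least $k^{h+1}$. The next theorem matches them up to a constant factor for all widths $o(n)$, and even for small linear width.

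\begin{theorem}[Hard instances for linear width]\label{thm:strong}
For every $k\ge6$ there is $\gamma_k>0$ such that, for infinitely many $n$, some uniquely satisfiable $k$-CNF formula on $n$ variables has the following property. In every order of the variables, resolution of width at most $\gamma_kn$ forces at most $3n/(k-2)$ variables. Hence strong PPSZ with this width succeeds with probability at most $2^{-n+3n/(k-2)}$.
\end{theorem}

Finally, the constant $2$ is not the answer at fixed strength.

\begin{theorem}[Hard instances for fixed strength]\label{thm:weak}
For every sufficiently large $k$ and every $w$, there are uniquely satisfiable $k$-CNF formulas $F$ on arbitrarily many variables $n$ with
\[
 \Prb[\PPSZ_w(F)\text{ succeeds}]\le2^{-n+1.99n/k}.
\]
\end{theorem}

The table lists the bounds on $k$ times the savings, up to terms that vanish as $k\to\infty$.
\begin{center}
\small
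\begin{tabular}{@{}lccc@{}}
\toprule
 & lower bound & upper bound, fixed strength & upper bound, width $o(n)$\\
\midrule
earlier work & $\pi^2/6$~\cite{PPSZ} & $2$~\cite{PST} & $O(\log k)$~\cite{PST}\\
this work & $\pi^2/6+10^{-8}$ & $1.99$ & $3$\\
\bottomrule
\end{tabular}
\end{center}
We do not determine the leading constant, and we obtain no new bound for $k=3$. The numerical gaps are not optimized. They are chosen so that every inequality can be checked by hand.

\subsection{Overview of the analysis}

For large $k$, the classical savings come from the last $O(n/k)$ steps of a run. We therefore read the order backwards and say that the last variable \emph{arrives} first. Whether a variable is forced depends on the variables that arrived before it, and fewer earlier arrivals can only help.

The first idea is to use this monotonicity in a change of measure. If two variables of the critical clause of $z$ have already arrived, then $z$ is very unlikely to be forced. Delaying $z$ then costs little for $z$ itself and harms no other variable. Our auxiliary law delays such variables with a small probability during a fixed time window. Both the gain and the entropy cost have order $n/k$.

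The second idea shows that the gain is positive. The obstacle is symmetry. If $k$ variables share a parity constraint, the first of them to arrive is forced, and reordering them changes nothing. We show that symmetry cannot persist for two consecutive levels of the clause trees. If many arcs of the critical-clause digraph have no reverse arc, or join variables with dissimilar clauses, delays help at the first level. Otherwise, flipping the two ends of an arc violates a further clause. Each variable of that clause typically either repeats a variable of the first level or starts a fresh critical clause. Both outcomes improve the classical estimate.

For Theorem~\ref{thm:strong}, we take a code with $3n/k$ parity checks and linear distance, and exclude its nonzero words by random clauses. The checks alone force at most $3n/k$ variables. A rank inequality shows that the random clauses are useless to narrow resolution unless the residual code has a large set of coordinates of small rank. The total size of such sets is bounded by essentially the same $3n/k$. For Theorem~\ref{thm:weak}, we weaken some vertex constraints in the graph formulas of~\cite{PST} so that the forced count begins to depend on the order.

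Section~\ref{sec:prelim} sets up clause trees and the classical estimate. Section~\ref{sec:unique} states the local estimate and derives Theorem~\ref{thm:main}. Section~\ref{sec:general} treats general formulas, and Section~\ref{sec:hard} constructs the hard instances. Appendix~\ref{app:local} proves the local estimate, Appendix~\ref{app:numbers} contains the arithmetic, and Appendix~\ref{app:hard} proves three lemmas used for the hard instances.

\subsection{Related work}

Clause trees, their analysis by a correlation inequality, and the partition into subcubes used in Section~\ref{sec:general} all come from~\cite{PPSZ}. Hertli extended the classical bound to general formulas for small $k$~\cite{Hertli11}, and he was the first to beat it for Unique-$3$-SAT~\cite{Hertli14}. Scheder and Steinberger~\cite{SS} showed that an improvement in the unique case yields a smaller improvement in general. The closest predecessor of Theorem~\ref{thm:main} is the work of Scheder~\cite{Scheder}, continued in~\cite{JC}. From it we take the change of measure and the preference for canonical critical clauses. His laws bias single placements and correlate fixed pairs of variables. Our law depends on the arrivals seen so far, and it moves variables in one direction only.

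The first exponential lower bounds for strong PPSZ, with savings $O(\log^2k/k)$, are due to Chen, Scheder, Talebanfard, and Tang~\cite{CSTT}. The bound $O(\log k/k)$ of~\cite{PST} holds up to width $n/k$; our $\gamma_k$ is smaller than $1/k$. Scheder and Talebanfard~\cite{ST} proved savings at most $(2+\eps)/k$ for width $O(\sqrt{\log\log n})$. In their terminology, Theorem~\ref{thm:strong} establishes Super Strong ETH for PPSZ with linear width. Its proof uses the width method of Ben-Sasson and Wigderson~\cite{BW}, an affine form of Tarsi's lemma~\cite{AL}, and a closure operation in the spirit of~\cite{AHI}. Theorem~\ref{thm:weak} builds on the graph formulas of~\cite{PST}, whose bound $2/k$ holds for all orders and for logarithmic strength.

Two recent manuscripts~\cite{OAIeth,Ant} claim subexponential algorithms for $k$-SAT. If they are correct, PPSZ is no longer asymptotically the fastest known algorithm. They do not concern the success probability of PPSZ or the number of isolated solutions, and we do not use them. A depth-three lower bound of $2^{\omega(\sqrt n)}$ for a specially constructed function appears in~\cite{OAIdepth}. Corollary~\ref{cor:coding} concerns codes and bounded bottom fan-in.

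\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} and~\ref{sec:unique} and Appendix~\ref{app:local}, we assume $16\le h\le k$ and $n\ge2k$. The formula $F$ has variable set $V$ and an $h$-isolated satisfying assignment $\alpha$. After negating variables, $\alpha$ is the all-ones assignment. We write $o(1)$ for a quantity that tends to zero as $h\to\infty$, uniformly in $k\ge h$ and in all other data.

\subsection{Clocks}

Give each variable $v$ a \emph{clock} $\tau_v\ge0$, and let the algorithm visit the variables in order of decreasing clocks. Independent clocks with any common continuous law give the uniform order. Put
\[
 S_t=\{v\in V:\tau_v<t\}.
\]
When $x$ is visited, the other unassigned variables are those of $S_{\tau_x}$. Unless stated otherwise, the clocks are independent and exponential with mean $k$. Thus a fixed set of $k$ variables misses $S_t$ with probability $e^{-t}$.

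\subsection{Critical clauses and clause trees}

Let $\sigma$ be a nonempty sequence of at most $h$ distinct variables. Setting exactly the entries of $\sigma$ to zero violates some clause $C_\sigma$. Its positive variables are entries of $\sigma$, and its negated variables are not. Choose a set $N(\sigma)$ of exactly $k$ variables that contains the negated variables of $C_\sigma$ and no entry of $\sigma$.

We make these choices first for sequences of length one; then $C_x$ is a critical clause for $x$. A longer sequence $\sigma$ with last entry $z$ is a \emph{restart} if $N(z)$ contains no entry of $\sigma$. In that case $C_z$ is a valid choice, and we require
\begin{equation}\label{eq:restart}
 C_\sigma=C_z,\qquad N(\sigma)=N(z).
\end{equation}

The \emph{clause tree} of $x$ has root $(x)$. A node $\sigma$ of length at most $h$ has the children $\sigma z$ for $z\in N(\sigma)$. Given $S\subseteq V$, say that $\sigma$ is \emph{cut by $S$} if $|\sigma|\le h$ and $\sigma z$ is cut by $S$ for every $z\in N(\sigma)\cap S$. Nodes of length $h+1$ are never cut. Being cut is preserved when $S$ shrinks, and it does not depend on which entries of $\sigma$ lie in $S$.

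\begin{lemma}[Cuts force variables~\cite{PPSZ}]\label{lem:cut}
If $w\ge k^h$ and $(x)$ is cut by $S_{\tau_x}$, then $x$ is forced.
\end{lemma}

\begin{proof}
The tree of $x$ carries at most $k^h$ clauses. Suppose that an assignment satisfies them, sets $x$ to zero, and has all its other zeros in $S_{\tau_x}$. Take a longest cut node $\sigma$ whose entries are all zero. The clause $C_\sigma$ must be satisfied by a negated variable $z\in N(\sigma)\cap S_{\tau_x}$. Then $\sigma z$ is a longer such node, a contradiction.
\end{proof}

We count only forced variables whose clocks are not too large:
\begin{equation}\label{eq:X}
 X(\tau)=\bigl|\{x:\ \tau_x<k/2\text{ and }(x)\text{ is cut by }S_{\tau_x}\}\bigr|.
\end{equation}
The cutoff is used in Section~\ref{sec:general}.

\subsection{Change of measure and the classical estimate}

For laws $D\ll U$ on clock vectors, Jensen's inequality gives
\begin{equation}\label{eq:change}
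 \log_2\E_U\bigl[2^X\bigr]\ge\E_D[X]-\KL(D\|U),
\end{equation}
where $\KL$ is relative entropy in bits; see~\cite{Scheder}.

Define $q_0(t)=0$ and $q_{j+1}(t)=e^{-t(1-q_j(t))}$. This sequence increases to the least nonnegative solution $q(t)$ of $q=e^{-t(1-q)}$. We have $q(t)=1$ for $t\le1$, and $t=-\ln q/(1-q)$ for $t>1$. Integrating the inverse function gives
\begin{equation}\label{eq:basel}
 \int_0^\infty q(t)\,dt=\int_0^1\frac{-\ln u}{1-u}\,du=\frac{\pi^2}{6}.
\end{equation}

\begin{lemma}[Classical estimate~\cite{PPSZ}]\label{lem:classical}
A node $\sigma$ is cut by $S_t$ with probability at least $q_{h+1-|\sigma|}(t)$. This remains true after conditioning on the clocks of the entries of $\sigma$, and on $\tau_v\ge t$ for any fixed set of other variables $v$.
\end{lemma}

\begin{proof}
Use downward induction on $|\sigma|$, and put $j=h-|\sigma|$. For $z\in N(\sigma)$, the event that $\sigma z$ is cut is independent of $\tau_z$. So the event that $z\notin S_t$ or $\sigma z$ is cut has probability at least
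\[
 q_j+(1-q_j)e^{-t/k}\ge e^{-t(1-q_j)/k}.
\]
These $k$ events are increasing in the independent clocks. By Harris's inequality~\cite{Harris}, their intersection has probability at least the product of their probabilities, which is at least $q_{j+1}$. The clocks of the entries of $\sigma$ are irrelevant to the event, and removing other variables from $S_t$ preserves it.
\end{proof}

\section{Analysis of Unique-\texorpdfstring{$k$}{k}-SAT}\label{sec:unique}

\subsection{The local estimate}

Call a variable $z$ \emph{crowded} if $|N(z)\cap S_4|\ge2$. Call it \emph{movable} if it is crowded and $\tau_z\in[4,5)$. A variable $x$ with $\tau_x=t\in[4,5)$ is \emph{nearly forced} if both of the following hold:
\begin{enumerate}
\item $x$ is not crowded;
\item $(x)$ is cut by $S_t$, or by $S_t\setminus\{z\}$ for some movable $z$.
\end{enumerate}

\begin{proposition}[Local estimate]\label{prop:local}
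Uniformly for $t\in[4,5)$,
\[
 \frac1n\sum_{x\in V}\Prb[x\text{ is nearly forced}\mid\tau_x=t]\ge q(t)+g(t)-o(1),
\]
where
\[
 g(t)=0.45\,t(t-4)e^{-2t}-0.7\,t^2e^{-3t}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:local}. The positive term of $g$ comes from removing a movable variable. The negative term pays for the configurations that the proof discards, including those in which $x$ is crowded. Appendix~\ref{app:numbers} shows that
\begin{equation}\label{eq:G}
 \int_4^5g(t)\,dt>7.4\cdot10^{-5}.
\end{equation}

\subsection{The delayed law}

Fix $\eps=1/4000$. To \emph{delay} a variable means to replace its clock by $5$ plus a fresh exponential variable of mean $k$. Starting from exponential clocks $\tau$, define two laws.
\begin{itemize}
\item Under $D$, every movable variable is delayed independently with probability $\eps$.
\item Under $U$, every variable with clock in $[4,5)$ is delayed independently with probability $\eps$.
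\end{itemize}
Under $U$ the clocks are independent with a common continuous law, so $U$ induces the uniform order.

\begin{lemma}[Gain]\label{lem:gain}
$\E_D[X]\ge\bigl(\pi^2/6+7.4\cdot10^{-5}\eps-o(1)\bigr)n/k$.
\end{lemma}

\begin{proof}
Let $I_x$ indicate that $x$ is counted in~\eqref{eq:X} after the delays. Condition on the original clocks $\tau$, and put $t=\tau_x$. Delays only shrink $S_t$. If $t<k/2$ and $t\notin[4,5)$, then $x$ is not delayed, so $I_x=1$ whenever $(x)$ is cut by $S_t$.

For $t\in[4,5)$ we claim that
\begin{equation}\label{eq:mixture}
 \E[I_x\mid\tau]\ge(1-\eps)\,\mathbf 1[(x)\text{ is cut by }S_t]+\eps\,\mathbf 1[x\text{ is nearly forced}].
\end{equation}
If both events hold, then $x$ is not movable and $I_x=1$. If only the first holds, then $I_x=1$ unless $x$ is delayed. If only the second holds, then $x$ is not movable, and $I_x=1$ whenever the variable $z$ in the definition is delayed. This proves~\eqref{eq:mixture}.

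The clock $\tau_x$ has density $e^{-t/k}/k$. Lemma~\ref{lem:classical} and Proposition~\ref{prop:local} therefore give
\[
 \frac kn\,\E_D[X]\ge\int_0^{k/2}q_h(t)e^{-t/k}\,dt+\eps\int_4^5g(t)e^{-t/k}\,dt-o(1).
\]
By monotone convergence and~\eqref{eq:basel}, the first integral is $\pi^2/6-o(1)$. Now apply~\eqref{eq:G}.
\end{proof}

\begin{lemma}[Entropy]\label{lem:entropy}
$\KL(D\|U)\le\bigl(0.133\,\eps^2+o(1)\bigr)n/k$.
\end{lemma}

\begin{proof}
Reveal $S_4$ and the clocks of its members. These data have the same law under $D$ and $U$, and they determine the crowded variables. Given the data, the remaining clocks are independent under both laws. A crowded variable has the same conditional law under both.

Any other variable outside $S_4$ has its clock in $[4,5)$ with probability $p=1-e^{-1/k}$ under $D$, and $p'=(1-\eps)p$ under $U$. Its laws conditional on $[4,5)$ agree, and by memorylessness so do its laws conditional on $[5,\infty)$. Bounding relative entropy by the $\chi^2$-divergence, this variable contributes at most
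\[
 \frac{(p-p')^2}{p'(1-p')\ln2}=\frac{\eps^2(1+o(1))}{(1-\eps)k\ln2}.
\]
A variable fails to be crowded with probability $e^{-4}\bigl(1+k(e^{4/k}-1)\bigr)=5e^{-4}+o(1)$. The chain rule and the inequality $5e^{-4}/((1-\eps)\ln2)<0.133$ complete the proof.
\end{proof}

\subsection{Proof of Theorem~\texorpdfstring{\ref{thm:main}}{1.1}}

At $\eps=1/4000$ we have
\[
 7.4\cdot10^{-5}\eps-0.133\,\eps^2=1.01875\cdot10^{-8}>10^{-8}.
\]
Choose $h$ so large that this margin absorbs the error terms of Lemmas~\ref{lem:gain} and~\ref{lem:entropy}, and put $k_0=h$. Then~\eqref{eq:change} gives
\begin{equation}\label{eq:moment}
 \E_U\bigl[2^X\bigr]\ge2^{\cnew n/k}.
\end{equation}
The law $U$ induces the uniform order, and $\Forced(\alpha)\ge X$ by Lemma~\ref{lem:cut}. The theorem follows from~\eqref{eq:success}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:coding}]
The events $\PPSZ_w(F)=\alpha$ are disjoint for distinct $\alpha$, which gives the first claim. In a disjunction that decides the code, each formula accepts only codewords. All its satisfying assignments are therefore $h$-isolated. The code has $2^{n-O(\log n)}$ words, since $h$ is a constant, and the second claim follows.
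\end{proof}

\section{Extension to general \texorpdfstring{$k$}{k}-SAT}\label{sec:general}

We use the partition argument of~\cite{PPSZ}. It loses nothing here because $X$ ignores all variables with clocks above $k/2$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Start with the whole cube. While some subcube contains two satisfying assignments, split it on a variable where they differ. At the end, each subcube contains exactly one satisfying assignment $\alpha$. If $B_\alpha$ is the set of variables fixed in that subcube, then
\begin{equation}\label{eq:kraft}
 \sum_\alpha2^{-|B_\alpha|}=1.
\end{equation}
Fix $\alpha$ and put $b=|B_\alpha|$. By~\eqref{eq:kraft}, it suffices to prove
\begin{equation}\label{eq:one-solution}
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-n+\cnew n/k-b}.
\end{equation}
If $b>n/2$, this follows from the trivial bound $2^{-n}$.

Otherwise, fix the variables of $B_\alpha$ according to $\alpha$. This leaves a uniquely satisfiable formula $F'$ on $n-b\ge2k$ variables. Draw all $n$ clocks from $U$, and let $X$ be the count~\eqref{eq:X} for $F'$. With probability at least $e^{-b/2}$, independently of $X$, all clocks in $B_\alpha$ are at least $k/2$. On this event, $B_\alpha$ is assigned before every variable counted by $X$, so these variables are forced in the run on $F$. Equations~\eqref{eq:success} and~\eqref{eq:moment} give
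\[
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-n}e^{-b/2}\,2^{\cnew(n-b)/k}.
\]
Since $e^{-1/2}>2^{-3/4}$ and $\cnew/k<1/4$, this implies~\eqref{eq:one-solution}.
\end{proof}

\section{Hard instances}\label{sec:hard}

In both constructions, the unique satisfying assignment is the all-zero assignment.

\subsection{Linear width}\label{sec:strong}

Fix $k\ge6$. The formula has two ingredients.

\begin{importedtheorem}[Gallager~\cite{Gallager}]
There is $\delta>0$, depending on $k$, such that for infinitely many $n$ some linear code $\mathcal C\subseteq\F_2^n$ of minimum distance at least $\delta n$ is defined by $3n/k$ parity checks on $k$ variables each.
\end{importedtheorem}

\begin{lemma}[Blocking sets]\label{lem:blocks}
There is $\gamma>0$, depending on $k$ and $\delta$, such that for all large $n$ some family $\mathcal H$ of $k$-subsets of $[n]$ has the following properties.
\begin{enumerate}
\item Every set of at least $\delta n$ elements contains a member of $\mathcal H$.
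\item Any $j\le\gamma n$ members of $\mathcal H$ cover at least $(k-2)j$ elements.
\end{enumerate}
\end{lemma}

A random family works; see Appendix~\ref{app:hard}. Let $F$ consist of the clauses that encode the parity checks, together with the clause $\bigvee_{v\in e}\bar v$ for every $e\in\mathcal H$. By the first property, every nonzero codeword violates one of the latter clauses. Hence zero is the unique satisfying assignment.

Tarsi's lemma~\cite{AL} states that a minimally unsatisfiable formula has more clauses than variables. We need the following affine form, whose proof is in Appendix~\ref{app:hard}. Say that a set $e$ of coordinates \emph{blocks} a vector if the vector is identically one on $e$.

\begin{lemma}[Minimal covers]\label{lem:cover}
Let $P\subseteq\F_2^n$ be a nonempty affine subspace. Suppose that every point of $P$ is blocked by one of $e_1,\dots,e_j$, and that no proper subfamily has this property. Then the projection of $P$ onto $e_1\cup\dots\cup e_j$ has dimension less than $j$.
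\end{lemma}

Let $\rk(T)$ be the dimension of the projection of $\mathcal C$ onto $T$, and put $\rk(T\mid B)=\rk(T\cup B)-\rk(B)$. This is the dimension of the projection onto $T$ of the subcode $\mathcal C_B$ that vanishes on $B$. Call $B$ \emph{closed} if
\begin{equation}\label{eq:closed}
 |T|<(k-3)\rk(T\mid B)\qquad\text{for every nonempty }T\subseteq[n]\setminus B.
\end{equation}

\begin{lemma}[Variables outside a closed set]\label{lem:width}
Let $\gamma n\ge2$, let $B$ be closed, and let $A\subseteq B$ and $x\notin B$. Every resolution derivation of $\bar x$ from $F|_{A=0}$ contains a clause of width greater than $\gamma n/(2k)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:closed} with $T=\{x\}$, the set $P=\{c\in\mathcal C_B:c_x=1\}$ is a nonempty affine hyperplane of $\mathcal C_B$. For a clause $C$, let $P_C$ be the set of points of $P$ that falsify $C$. Let $\mu(C)$ be the least number of members of $\mathcal H$ that together block all of $P_C$. It is finite because $P$ consists of nonzero codewords. Every clause of $F|_{A=0}$ has $\mu\le1$. The value of $\mu$ on a resolvent is at most the sum of its values on the two premises.

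Suppose that $j=\mu(C)$ satisfies $1\le j\le\gamma n$. Then $P_C$ is a nonempty affine subspace of $P$, of some codimension $s\le|C|$. Let $T$ be the union of $j$ members that block it. Each of them blocks some point, so $T$ is disjoint from $B$. Since $P_C$ has codimension $s+1$ in $\mathcal C_B$, Lemma~\ref{lem:cover} gives $\rk(T\mid B)\le j+s$. Therefore
\[
 (k-2)j\le|T|<(k-3)(j+s),
\]
and so
\begin{equation}\label{eq:js}
 j<(k-3)s.
\end{equation}

For $C=\bar x$ we have $P_C=P$ and $s=0$. Thus~\eqref{eq:js} is impossible, and $\mu(\bar x)>\gamma n$. The first clause of the derivation with $\mu>\gamma n/2$ is not an initial clause, so it has $\mu\le\gamma n$. By~\eqref{eq:js}, its width exceeds $\gamma n/(2k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Put $\gamma_k=\gamma/(2k)$ and fix any order. We maintain a set $B$ that contains all visited variables, starting from $B=\varnothing$. Before each visit, we repeatedly add to $B$ a set $T$ that violates~\eqref{eq:closed}, until $B$ is closed. After the visit, we add the visited variable. By Lemma~\ref{lem:width}, every forced variable belongs to one of the added sets $T$.

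The quantity $|B|-\rk(B)$ never decreases. It starts at zero and ends at $n-\dim\mathcal C\le3n/k$. Adding a violating set $T$ raises it by
\[
 |T|-\rk(T\mid B)\ge\frac{k-4}{k-3}\,|T|.
\]
The number of forced variables is therefore at most $\frac{k-3}{k-4}\cdot\frac{3n}{k}$. For $k\ge6$, this is at most $3n/(k-2)$.
\end{proof}

\subsection{Fixed strength}\label{sec:weak}

Put $d=k-1$ and $r=\lfloor d/3\rfloor$. We use a $d$-regular graph whose vertices are divided into a \emph{core} of size $M$ and an independent set $W$, with every core vertex having exactly $r$ neighbors in $W$. For one example, take a connected $(d-r)$-regular core on $2d$ vertices, split it into equal halves, and join each half completely to $r$ new vertices. A finite connected graph has finite covers of arbitrarily large girth, because its fundamental group is free and hence residually finite. Passing to a cover, we may assume that the graph is arbitrarily large and has girth greater than $2w+5$.

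The variables are the $n=M(d+r)/2$ edges. The formula $F$ has three kinds of clauses.
\begin{enumerate}
\item[(a)] For each core vertex $v$ and each edge $e$ at $v$: if $e=1$, then another edge at $v$ equals $1$.
\item[(b)] For all distinct $v,v'\in W$ and all edges $e$ at $v$ and $f$ at $v'$: if $e=f=1$, then another edge at $v$ equals $1$.
\item[(c)] For all edges $e,f$ whose nearest endpoints are at distance greater than $w$: $\bar e\vee\bar f$.
\end{enumerate}
Each clause has at most $d+1=k$ literals. In (a) and (b), we call $v$ the \emph{center} of the clause. The clauses (c) are the bridges of~\cite{PST}.

Suppose that a nonempty edge set satisfies $F$. By (c), it lies in a ball of radius $w+2$, so it is a forest. It has two leaves, which lie in $W$ by (a). Their edges violate (b). Hence zero is the unique satisfying assignment.

In this subsection the clocks are exponential with mean $d$. A \emph{core edge} has both endpoints in the core. For a core vertex $u$, let $\kappa_u$ be the time at which the component of $u$, in the graph of arrived core edges, first contains a cycle. Let $Y$ count the vertices $v\in W$ whose first edge to arrive, say $\{v,u\}$, has clock greater than $\kappa_u$.

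\begin{lemma}[Forced edges]\label{lem:forced-edges}
The number of variables forced by $\PPSZ_w$ is at most $2n/d-Y$.
\end{lemma}

\begin{proof}
Fix an edge $x$ and any $w$ clauses, and mark their centers. In two cases we find a path through $x$, contained in $S_{\tau_x}\cup\{x\}$, whose indicator satisfies these clauses. This shows that $x$ is not forced.

First, suppose that $x$ lies on a cycle of $S_{\tau_x}\cup\{x\}$. The cycle has at least two unmarked vertices. As in~\cite{PST}, extend $x$ along the cycle in each direction up to the first unmarked vertex. Every marked vertex has degree zero or two in this path, so the chosen clauses of kinds (a) and (b) hold. The path has at most $w$ interior vertices, so (c) holds.

Second, suppose that $x=\{v,u\}$ is an edge counted by $Y$. Then some path of core edges in $S_{\tau_x}$ starts at $u$ and has more than $w$ vertices. Follow it up to its first unmarked vertex, and attach $x$. The chosen clauses of kinds (a) and (c) hold as before. All clauses (b) hold because the path meets only one vertex of $W$.

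The edges outside the first case form a forest on the $2n/d$ vertices of the graph. This forest includes the $Y$ edges of the second case, since each is the first to arrive at its endpoint in $W$.
\end{proof}

\begin{lemma}[Exponential moment]\label{lem:Y}
For all sufficiently large $k$, we have $\E[2^{-Y}]\le e^{-0.0076M}$.
\end{lemma}

The proof is in Appendix~\ref{app:hard}.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We have $M=2n/(d+r)\ge1.5n/d$. Lemmas~\ref{lem:forced-edges} and~\ref{lem:Y} give
\[
 \E\bigl[2^{\Forced}\bigr]\le2^{2n/d}e^{-0.0114n/d}\le2^{1.985n/d}.
\]
For large $k$ this is at most $2^{1.99n/k}$, and~\eqref{eq:success} gives the theorem.
\end{proof}

\appendix

\section{Proofs for the local estimate}\label{app:local}

Fix $t\in[4,5)$ and put
\[
 q=q(t),\qquad\theta=te^{-t},\qquad\varphi=\frac{t-4}{t},\qquad b=e^{-t}+\theta q.
\]
Appendix~\ref{app:numbers} verifies that
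\begin{equation}\label{eq:small}
 \theta<0.0733,\qquad b\le q<0.02,\qquad(1+\theta)(q-b)\le0.7\,t^2e^{-3t},
\end{equation}
and that $q_j\to q$ uniformly on $[4,5]$. By Lemma~\ref{lem:classical}, a node of length at most three is thus cut with probability at least $q-o(1)$. Here and below, ``cut'' means cut by $S_t$.

We use two facts about exponential clocks. Given $\tau_z<t$, the probability that $\tau_z\ge4$ is $\varphi+o(1)$. Among $j\le k$ unconditioned variables, at least two lie in $S_4$ with probability
\begin{equation}\label{eq:poisson}
 1-e^{-\lambda}\bigl(1+j(e^{4/k}-1)\bigr)=1-(1+\lambda)e^{-\lambda}-o(1),\qquad\lambda=\frac{4j}{k}.
\end{equation}
Every conditioning below constrains the clocks one at a time, so they remain independent.

\subsection{Restarts}

\begin{lemma}[Reward at a restart]\label{lem:restart}
Let $\sigma$ be a restart of length two or three, with first entry $x$ and last entry $z$. Condition on $\tau_x=t$, on the other entries of $\sigma$ lying in $S_t$, and on $Z\cap S_t=\varnothing$ for a fixed set $Z$ that contains no entry of $\sigma$. Then
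\[
 \Prb[\sigma\text{ is cut or }z\text{ is movable}]\ge q+\frac\varphi2-o(1).
\]
\end{lemma}

\begin{proof}
Given $\tau_z<4$, the node is cut with probability at least $q-o(1)$.

Now condition on $\tau_z\ge4$. The set $N(\sigma)=N(z)$ contains no entry of $\sigma$. Let $j=|N(z)\setminus Z|$ count its unconditioned variables, and put $\lambda=4j/k$. If none of them lies in $S_t$, then $\sigma$ is cut. This has probability at least $e^{-5\lambda/4}\ge(1-\lambda/4)e^{-\lambda}$. If two of them lie in $S_4$, then $z$ is movable. The two events are disjoint. By~\eqref{eq:poisson}, their total probability is at least
\[
 1-\frac54\lambda e^{-\lambda}-o(1)\ge1-\frac5{4e}-o(1)\ge q+\frac12-o(1).
\]
Averaging the two cases, with weights $1-\varphi+o(1)$ and $\varphi+o(1)$, proves the lemma.
\end{proof}

\subsection{Rewards of arcs}

Draw an arc $x\to y$ for every $y\in N(x)$, so that there are $kn$ arcs. The arc is \emph{two-way} if $x\in N(y)$, and \emph{one-way} otherwise. Let $i(x)$ count the one-way arcs entering $x$. Define
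\[
 R(x,y)=\Prb\bigl[x\text{ is nearly forced}\bigm|\tau_x=t,\ N(x)\cap S_t=\{y\}\bigr].
\]
Under this conditioning $x$ is not crowded. It is nearly forced whenever $(x,y)$ is cut or $y$ is movable. We compare $R(x,y)$ with the target value
\[
 R_*=b+0.45\,\theta\varphi.
\]

\begin{lemma}[Three kinds of arcs]\label{lem:arcs}
Up to an error $o(1)$, the following bounds hold.
\begin{enumerate}
\item If $x\to y$ is one-way, then $R(x,y)\ge R_*+\theta\varphi$.
\item If it is two-way and $|N(y)\setminus N(x)|\ge k/10$, then $R(x,y)\ge R_*$.
\item If it is two-way and $|N(y)\setminus N(x)|<k/10$, then
\[
 R(x,y)\ge R_*-\theta\varphi\,\frac{i(x)+i(y)}{2k}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the error terms. In the first case, $(x,y)$ is a restart. Lemma~\ref{lem:restart} gives $R(x,y)\ge q+\varphi/2$. This suffices because $q\ge b$ and $1.45\theta<1/2$.

In the second case, $N(y)$ contains at least $k/10-1$ unconditioned variables. Given $\tau_y\ge4$, Equation~\eqref{eq:poisson} shows that $y$ is movable with probability at least $1-1.4e^{-0.4}>0.06$. Given $\tau_y<4$, the node $(x,y)$ is cut with probability at least $q$. Hence
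\[
 R(x,y)\ge q+(0.06-q)\varphi\ge q+0.04\varphi\ge R_*.
\]

In the third case we go one level deeper. Put $J=N(x,y)\setminus N(x)$. The variables of $J$ are unconditioned, and the other variables of $N(x,y)$ lie outside $S_t$. If $J\cap S_t=\varnothing$, then $(x,y)$ is cut. This has probability
\begin{equation}\label{eq:empty}
 e^{-t|J|/k}\ge e^{-t}+\frac\theta k\,(k-|J|).
\end{equation}
For each $z\in J$, the event $J\cap S_t=\{z\}$ has probability
\begin{equation}\label{eq:single}
 (e^{t/k}-1)\,e^{-t|J|/k}\ge\frac\theta k.
\end{equation}
On that event, $x$ is nearly forced whenever $(x,y,z)$ is cut or $z$ is movable. The conditional probability of this is always at least $q$. By Lemma~\ref{lem:restart}, it is at least $q+\varphi/2$ if $(x,y,z)$ is a restart.

Let $m$ count the variables $z\in J$ for which $(x,y,z)$ is not a restart. The events in~\eqref{eq:empty} and~\eqref{eq:single} are disjoint, and $q+\varphi/2\le1$. Summing their contributions gives
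\begin{equation}\label{eq:third}
 R(x,y)\ge e^{-t}+\frac\theta k\Bigl(kq+(k-m)\frac\varphi2\Bigr)=b+\frac{\theta\varphi}{2}\Bigl(1-\frac mk\Bigr).
\end{equation}

It remains to bound $m$. A variable $z$ counted by $m$ has $x\in N(z)$ or $y\in N(z)$. If $x\in N(z)$, then $z\to x$ is one-way, because $z\notin N(x)$. If $y\in N(z)$, then either $z\to y$ is one-way or $z\in N(y)\setminus N(x)$. Thus
\[
 m\le i(x)+i(y)+\frac k{10}.
\]
Substituting this into~\eqref{eq:third} proves the third bound.
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $L=\sum_xi(x)$ be the number of one-way arcs. Each variable is the tail of at most $k$ two-way arcs, and hence also the head of at most $k$. So the sum of $i(x)+i(y)$ over all two-way arcs is at most $2kL$. In Lemma~\ref{lem:arcs}, the total deficit of the third kind is therefore at most $\theta\varphi L$. This is exactly the total surplus of the first kind. Consequently,
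\[
 \frac1{kn}\sum_{x\to y}R(x,y)\ge R_*-o(1).
\]

Given $\tau_x=t$, the set $N(x)\cap S_t$ is empty with probability $e^{-t}$, and then $x$ is nearly forced. For each $y\in N(x)$, it equals $\{y\}$ with probability at least $\theta/k$. The average in the proposition is thus at least $e^{-t}+\theta R_*-o(1)$. Finally, the definition of $b$ and~\eqref{eq:small} give
\[
 e^{-t}+\theta R_*=q-(1+\theta)(q-b)+0.45\,\theta^2\varphi\ge q+g(t).\qedhere
\]
\end{proof}

\section{Numerical certificates}\label{app:numbers}

\subsection{The local estimate}

Let $4\le t\le5$. Since $e^{-4}<0.01832$, we have $\theta\le4e^{-4}<0.0733$. The increasing map $u\mapsto e^{-t(1-u)}$ sends $1.09e^{-t}$ to
\[
 e^{-t}e^{1.09\theta}<e^{-t}e^{0.08}<1.09e^{-t}.
\]
Hence $q\le1.09e^{-t}<0.02$. On $[0,q]$ the map has derivative at most $tq<0.08$, so $q-q_j\le0.08^j$.

From $q=e^{-t}e^{tq}$ we obtain
\[
 0\le q-b=e^{-t}(e^{tq}-1-tq)\le e^{-t}e^{tq}\,\frac{(tq)^2}{2}=\frac{t^2q^3}{2}.
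\]
Since $1.0733\cdot1.09^3/2<0.7$, this proves~\eqref{eq:small}. Appendix~\ref{app:local} also uses $5/(4e)<0.46$ and $1.4e^{-0.4}<0.939$.

\subsection{The gain and the entropy cost}

Integration by parts gives
\begin{align*}
 \int_4^5t(t-4)e^{-2t}\,dt&=e^{-8}\,\frac{5-17e^{-2}}{4}>3.354\cdot10^{-4}\cdot0.6748,\\
 \int_4^\infty t^2e^{-3t}\,dt&=\frac{170}{27}\,e^{-12}<\frac{170}{27}\cdot6.145\cdot10^{-6}.
\end{align*}
Thus $\int_4^5g>1.018\cdot10^{-4}-2.71\cdot10^{-5}>7.4\cdot10^{-5}$, which is~\eqref{eq:G}. For Lemma~\ref{lem:entropy},
\[
 \frac{5e^{-4}}{(1-\eps)\ln2}<\frac{0.0916}{0.99975\cdot0.6931}<0.133.
\]

\subsection{The hard instances}

Using $0.04978<e^{-3}<0.04979$ and $-\ln(1-u)\le u/(1-u)$, we get
\begin{equation}\label{eq:hard-number}
 \frac23e^{-3}+\ln\Bigl(1-\frac12e^{-3}\Bigr)>0.03318-0.02554>0.0076.
\end{equation}

\section{Proofs for the hard instances}\label{app:hard}

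\subsection{Blocking sets}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Put $\Delta=\lceil(2/\delta)^k\rceil$ and $\gamma=1/(4\Delta e^kk^2)$. Choose $\Delta n$ independent uniform $k$-subsets of $[n]$. For large $n$, each lies in a given set of size at least $\delta n$ with probability at least $(\delta/2)^k$. So the first property fails with probability at most $2^ne^{-n}$.

If the second property fails for some $j$, then $j$ of the chosen sets lie in a set of size $(k-2)j$. For $j\le\gamma n$, this has probability at most
\[
 \binom{\Delta n}{j}\binom{n}{(k-2)j}\Bigl(\frac{(k-2)j}{n}\Bigr)^{kj}
 \le\Bigl(\frac{\Delta e^{k-1}(k-2)^2j}{n}\Bigr)^j\le4^{-j}.
\]
These bounds sum to at most $1/3$. Both properties therefore hold with positive probability.
\end{proof}

\subsection{Minimal covers}

We follow the usual proof of Tarsi's lemma, with Hall's theorem replaced by Rado's theorem~\cite{Rado}. The latter states that finitely many finite sets of vectors have linearly independent representatives if any $m$ of the sets together span a space of dimension at least $m$.

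\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Regard the coordinates as linear forms on the direction space of $P$. For $J\subseteq[j]$, let $L_J$ be the span of the coordinates in $\bigcup_{i\in J}e_i$. The dimension in the lemma is $\dim L_{[j]}$.

Let $J$ maximize $|J|-\dim L_J$, and suppose that $J\ne[j]$. For every $I$ disjoint from $J$, maximality gives $\dim L_{I\cup J}-\dim L_J\ge|I|$. By Rado's theorem, there are coordinates $x_i\in e_i$, for $i\notin J$, that are linearly independent modulo $L_J$. Since $J$ is a proper subfamily, some point of $P$ is blocked by no $e_i$ with $i\in J$. By independence, we can move this point within $P$ so that all $x_i$ become zero while the coordinates in $\bigcup_{i\in J}e_i$ stay fixed. The new point is blocked by none of the sets, a contradiction.

Thus $[j]$ is the only maximizer. Comparing it with $\varnothing$ gives $j-\dim L_{[j]}>0$.
\end{proof}

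\subsection{The exponential moment}

\begin{proof}[Proof of Lemma~\ref{lem:Y}]
Put
\[
 \lambda=\frac{re^{-3}}{2d},\qquad\rho=\frac{d-r-2}{2d}.
\]
Condition on the clocks of the core edges. At each $v\in W$, the first edge arrives at an exponential time of mean one, and it is uniform among the $d$ edges independently of that time. So the vertices $v\in W$ contribute to $Y$ independently, with probabilities $d^{-1}\sum_{u\sim v}e^{-\kappa_u}$. The tangent bound $e^{-\kappa}\ge e^{-3}(4-\kappa)$ now gives
\begin{equation}\label{eq:conditional-Y}
 \E[2^{-Y}\mid\text{core clocks}]\le\exp\Bigl(-\frac r{2d}\sum_ue^{-\kappa_u}\Bigr)\le\exp\Bigl(-4\lambda M+\lambda\sum_u\kappa_u\Bigr).
\end{equation}

Let $T_t$ be the set of core vertices whose component in the graph of arrived core edges is a tree at time $t$. Then $\sum_u\kappa_u=\int_0^\infty|T_t|\,dt$. Each arrival of a core edge touching $T_t$ lowers the number of tree components by exactly one, and no other arrival changes $T_t$. There are $M$ tree components at the start and none at the end. These arrivals therefore divide the integral into exactly $M$ phases.

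In a phase with $T_t=T$, at least $(d-r)|T|/2$ core edges touch $T$, and fewer than $|T|$ of them have arrived. Given the past, the length of the phase is thus exponential with rate at least $\rho|T|$. Its contribution to the integral is exponential with rate at least $\rho$. For large $k$ we have $\lambda<\rho$, and successive conditioning gives
\[
 \E\exp\Bigl(\lambda\sum_u\kappa_u\Bigr)\le(1-\lambda/\rho)^{-M}.
\]
Together with~\eqref{eq:conditional-Y}, this yields
\[
 \E[2^{-Y}]\le\exp\Bigl(-M\bigl(4\lambda+\ln(1-\lambda/\rho)\bigr)\Bigr).
\]
As $k\to\infty$, we have $\lambda\to e^{-3}/6$ and $\rho\to1/3$. The lemma follows from~\eqref{eq:hard-number}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AL} R.~Aharoni and N.~Linial. Minimal non-two-colorable hypergraphs and minimal unsatisfiable formulas. \emph{J. Combin. Theory Ser. A}, 43:196--204, 1986.

\bibitem{AHI} M.~Alekhnovich, E.~A. Hirsch, and D.~Itsykson. Exponential lower bounds for the running time of DPLL algorithms on satisfiable formulas. \emph{J. Automated Reasoning}, 35:51--72, 2005.

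\bibitem{Ant} Anthropic. A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, Hexagon:2610.00577, October 2026.

\bibitem{BW} E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{J. ACM}, 48(2):149--169, 2001.

\bibitem{CSTT} S.~Chen, D.~Scheder, N.~Talebanfard, and B.~Tang. Exponential lower bounds for the PPSZ $k$-SAT algorithm. In \emph{SODA}, pages 1253--1263, 2013.

\bibitem{Gallager} R.~G. Gallager. \emph{Low-Density Parity-Check Codes}, Chapter~2. MIT Press, 1963.

\bibitem{GKPRST} M.~Gurumukhani, D.~Kleber, R.~Paturi, C.~Rosin, M.~Saks, and N.~Talebanfard. The exact complexity of Majority in depth-three circuits with bottom fan-in three. arXiv:2601.04072, 2026.

\bibitem{HKZZ} T.~D. Hansen, H.~Kaplan, O.~Zamir, and U.~Zwick. Faster $k$-SAT algorithms using Biased-PPSZ. In \emph{STOC}, pages 578--589, 2019.

\bibitem{Harris} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

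\bibitem{Hertli11} T.~Hertli. 3-SAT faster and simpler---Unique-SAT bounds for PPSZ hold in general. In \emph{FOCS}, pages 277--284, 2011.

\bibitem{Hertli14} T.~Hertli. Breaking the PPSZ barrier for Unique 3-SAT. In \emph{ICALP}, pages 600--611, 2014.

\bibitem{JC} T.~Jiang and S.~Cai. A better analysis for PPSZ for 3-SAT. arXiv:2607.10697, 2026.

\bibitem{OAIdepth} OpenAI. Beyond the square-root exponent for depth-three Boolean circuits. Preprint, September 2026.

\bibitem{OAIeth} OpenAI. The exponential time hypothesis is false. Preprint, October 2026.

\bibitem{PPSZ} R.~Paturi, P.~Pudl\'ak, M.~E. Saks, and F.~Zane. An improved exponential-time algorithm for $k$-SAT. \emph{J. ACM}, 52(3):337--364, 2005. Preliminary version in \emph{FOCS} 1998.

\bibitem{PPZ} R.~Paturi, P.~Pudl\'ak, and F.~Zane. Satisfiability coding lemma. \emph{Chicago J. Theoret. Comput. Sci.}, Article~11, 1999.

\bibitem{PST} P.~Pudl\'ak, D.~Scheder, and N.~Talebanfard. Tighter hard instances for PPSZ. In \emph{ICALP}, pages 85:1--85:13, 2017.

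\bibitem{Rado} R.~Rado. A theorem on independence relations. \emph{Quart. J. Math.}, 13:83--89, 1942.

\bibitem{Scheder} D.~Scheder. PPSZ is better than you think. \emph{TheoretiCS}, 3, Article~5, 2024.

\bibitem{SS} D.~Scheder and J.~Steinberger. PPSZ for general $k$-SAT and CSP---making Hertli's analysis simpler and 3-SAT faster. \emph{Comput. Complexity}, 33, Article~13, 2024.

\bibitem{ST} D.~Scheder and N.~Talebanfard. Super Strong ETH is true for PPSZ with small resolution width. In \emph{CCC}, pages 3:1--3:12, 2020.

\end{thebibliography}

\end{document}
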